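# The Kenyon–Okounkov conjecture for lozenge tilings of general domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the height fluctuations of uniformly random lozenge tilings converge to the Dirichlet Gaussian free field in the Kenyon–Okounkov complex structure, for every Lipschitz limit domain and every limit shape. Frozen regions, rough boundaries, disconnected liquid regions and holes of prescribed height are allowed. The main new tool is an exact Helffer–Sjöstrand representation for tilings.

## 1. Introduction

Berggren, Nicoletti and Russkikh [BNR] verified the hypotheses of the t-embedding theorem of [CLR] for the Aztec diamond. Their proof uses exact formulas, and they name domains without such formulas as the next goal. The underlying question is the conjecture of Kenyon and Okounkov [KO; Go, Lecture 11]: in a general domain, dimer height fluctuations converge to the Gaussian free field (GFF) in a complex structure determined by the limit shape.

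For lozenge tilings, the principal known cases are:

- specially constructed boundaries without frozen regions [Ke3, BLR, La];
- trapezoids and hexagons [Pe], holey hexagons [BG], and polygons with one horizontal upper side [H1];
- gluings of trapezoids, under regularity assumptions [BGG];
- simply connected polygons whose sides cycle through the three lattice directions, provided the liquid region is connected and no interior height is forced. This is the recent theorem of Huang [H2].

The general conjecture, restated in [H2, §2], has remained open. We prove it for Lipschitz limit domains.

### Statement

Let $e_1,e_2,e_3$ be unit vectors with sum zero, generating the triangular lattice. Write $x=se_3+re_1$ and use the area element $ds\,dr$.

A *domain* $D$ is a connected finite union of lattice triangles bounded by disjoint simple cycles. A *height function* on its vertices satisfies $h(x)\in(r+s)/3+\mathbb Z$ and, on every edge of $D$,
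$$h(x+e_i)-h(x)\in\{1/3,\,-2/3\}.$$
An edge with increment $-2/3$ is *covered*. Covered edges are the short diagonals of the lozenges of a tiling. We allow a boundary edge to be covered. The triangle behind it is then a *dent*, and the tiled region is $D$ minus its dents.

The tilings of a simply connected domain are the height functions with fixed boundary values. If there are holes, fixing the boundary values also fixes the heights of the holes.

**Assumptions.** Let $\Omega$ be a bounded Lipschitz domain. Let $D_N$ be domains with a bounded number of holes, such that $D_N/N\to\overline\Omega$ and $\partial D_N/N\to\partial\Omega$ in the Hausdorff metric. Let $h$ be uniform among the height functions on $D_N$ with prescribed boundary values. Assume that, for a continuous function $\mathfrak h$ on the plane,
$$\max_x|h(x)/N-\mathfrak h(x/N)|\to0\quad\text{in probability}.$$
This last condition says that a limit shape exists. It is the conclusion of the variational principle [CKP, Sh].

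Put $p_i=1/3-\partial_{e_i}\mathfrak h$. The *liquid region* $\Lambda\subset\Omega$ is the set where $\mathfrak h$ is differentiable and all $p_i>0$. On $\Lambda$, the *complex slope* $z$ is defined by
$$\arg(1+z)=\pi p_1,\qquad \arg z=\pi(1-p_2).$$
Put $v=\operatorname{Im}z/\pi$, and let $A$ be the symmetric divergence-form operator with
$$\langle\xi,A\xi\rangle=\int_\Lambda\frac{|\partial_r\xi-z\,\partial_s\xi|^2}{v}.$$
Here $\langle\cdot,\cdot\rangle$ denotes integration over $\Lambda$.

This form is $\pi$ times the Dirichlet form of the Kenyon–Okounkov complex structure, in which a lattice triangle has angle $\pi p_i$ opposite its side $e_i$. In particular, $A$ is invariant under cyclic relabelling of the $e_i$. Let $G$ be its Dirichlet Green operator, defined by exhaustion of $\Lambda$. Finally, set
$$Y_\varphi=N^{-2}\sum_x\varphi(x/N)\,h(x).$$

**Theorem 1.** *For every continuous $\varphi:\mathbb R^2\to\mathbb R$, we have $\operatorname{Var}Y_\varphi\to\langle\varphi,G\varphi\rangle$, and $Y_\varphi-\mathbb EY_\varphi$ converges in law to a centred Gaussian with this variance.*

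By linearity the convergence is joint in $\varphi$. Thus $\sqrt\pi\,(h-\mathbb Eh)$ converges to independent Dirichlet GFFs on the components of $\Lambda$, and to zero elsewhere. No regularity of the arctic curve or of the microscopic boundary is assumed, and test functions may cross both. We do not treat dominoes, periodic weights or fluctuating hole heights.

### Method

Section 3 expresses the covariance of the uniform measure as the Green function of a reversible random walk on the moves of the Luby–Randall–Sinclair chain [LRS]. This is an analogue of the Helffer–Sjöstrand representation for gradient fields [HS, NS], and it builds on Wilson's drift computation [Wi].

The representation controls the frozen boundary (§4) and the rough boundary (§7), and it fixes the normalization (§6). Harmonicity in the bulk (§5) follows from Aggarwal's local statistics theorem, using the closed forms that underlie T-graphs and t-embeddings [KS, Ke3, CLR]. Gaussianity is proved in §8.

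Throughout, $C$ and $c$ are positive constants independent of $N$.

## 2. Quoted results

Colour the lattice triangles black and white according to orientation. A *test triangle* is a closed triangle $T\subset\Lambda$ positively homothetic to a black triangle, together with lattice triangles $T_N$ such that $T_N/N\to T$. Every unit triangle of $T_N$ with a side on $\partial T_N$ is black.

**(A) Order and concentration** [CEP, Sh]. Height functions are closed under maximum and minimum. If $h\le h'$, one can pass from $h$ to $h'$ by raising one vertex at a time. The uniform measure is monotone in the boundary values, and it satisfies the FKG inequality on every sublattice.

By Azuma's inequality there are $\theta_N\to0$ such that
$$\mathcal G=\{|h(x)-N\mathfrak h(x/N)|\le\theta_NN\text{ for all }x\}$$
has probability $1-O(N^{-100})$. Configurations outside $\mathcal G$ are therefore negligible in every sum below. On $\mathcal G$, a lattice segment of length of order $N$, lying in $N$ times a compact subset of $\Lambda$, contains a covered edge.

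Let $\mathcal G_T$ be the event that the same bound holds at all vertices not interior to $T_N$. Boundary values of a height function on $T_N$ are *good* if they obey this bound.

**(B) Regularity.** By [CKP], applied to conditional laws, $\mathfrak h$ maximizes entropy on every triangle in $\Omega$. By [DS, Theorem 4.1] (see also [ADPZ]), $\Lambda$ is open, $\mathfrak h$ is smooth on $\Lambda$, and $\min_ip_i\to0$ on approaching any point of $\partial\Lambda\cap\Omega$.

On $\Lambda$ the Burgers equation $\partial_rz=z\,\partial_sz$ holds [KO]. Expanding $A$ and using this equation gives
$$vA\xi=-\partial_r^2\xi-\partial_s\big(|z|^2\partial_s\xi-2\operatorname{Re}z\,\partial_r\xi\big).\tag{1}$$

**(C) Determinants** [Ke1, Ke2, KOS]. Let $K$ be the white-by-black adjacency matrix of $T_N$ minus its dents. Given the boundary values, the lozenges $(b_j,w_j)$ all occur with probability $\det[K^{-1}(b_i,w_j)]$.

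The ergodic Gibbs measure $\mu_p$ of a liquid slope $p$ has the same description, with a kernel $K_p^{-1}$. Put $(t_1,t_2,t_3)=(z,-1-z,1)$. Choose a nonzero function $E$ on triangles such that $E(w)=t_iE(b)$ whenever $w$ and $b$ share a side parallel to $e_i$. With $\zeta(se_3+re_1)=s+zr$, there is a constant $\lambda_0\ne0$ such that
$$K_p^{-1}(b,w)=\operatorname{Re}\frac{\lambda_0E(w)}{E(b)\,\zeta(b-w)}+O\Big(\frac{|E(w)/E(b)|}{|b-w|^2}\Big).\tag{2}$$

On the edges of a line parallel to $e_i$, this kernel is conjugate to the discrete sine kernel of density $p_i$. Also, every finite set of lozenges that extends to a tiling of the plane has positive $\mu_p$-probability. Indeed, it can be inserted into a large box whose boundary heights are close to a plane of slope $p$.

**(D) Local statistics** [Ag, Theorem 1.5]. For any sequence of good boundary values and any vertices $x_N$ with $x_N/N\to x\in T^\circ$, the conditional law of the tiling near $x_N$ converges to $\mu_{p(x)}$.

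To apply the cited theorem literally, erect an outward lattice triangle on each maximal run of covered boundary edges. The tiling of these added triangles is forced. Since the sequences are arbitrary, the convergence is uniform over good boundary values and over compact subsets of $T^\circ$.

## 3. A Helffer–Sjöstrand representation

Fix a domain $D$ and boundary values. Let $\mathcal Z$ be the number of height functions, and write $\sum'=\mathcal Z^{-1}\sum$.

Let $\mathbf e_i$ be the standard basis of $\mathbb Z^3$. Define the linear map $\Pi$ by $\Pi\mathbf e_i=e_i$, and put $\bar q=(q_1+q_2+q_3)/3$. A *cube* is a point $q\in\mathbb Z^3$ over a vertex of $D$. It is *present* if $\bar q\le h(\Pi q)$.

The condition on increments says exactly that, along each edge of $D$, if $q+\mathbf e_i$ is present then so is $q$. A *row* is a line $r=\text{const}$. The cube $q$ lies over row $q_1-q_2$.

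A *rod* of length $k$ is a set $\{q,q+\mathbf e_3,\dots,q+(k-1)\mathbf e_3\}$ lying over interior vertices. A maximal rod is a *track*. A *move* is a pair $a=(h,h+S)$ of height functions, the second obtained by adding a rod $S=S_a$. Write $k_a$ for its length and $r_a$ for its row. A move of length one is a *flip*.

For a function $F$ of $h$, put $dF(a)=F(h+S)-F(h)$. The generator
$$\mathcal LF(h)=\sum_{a=(h,\cdot)}\frac{dF(a)}{k_a}-\sum_{a=(\cdot,h)}\frac{dF(a)}{k_a}$$
is symmetric and irreducible.

We make the set of moves into a network with symmetric conductances $C_{ab}$. There are three kinds of links. In the first two, $S$ and $S'$ lie on different tracks.

- **Parallel links** join $(h,h+S)$ and $(h+S',h+S+S')$. The conductance is $|S|/|S'|$.
- **Contacts** join $(h,h+S)$ and $(h+S,h+S+S')$ when $h+S'$ is not a height function. The conductance is $1$.
- **Nested links** join moves $a,b$ that share their lower or their upper configuration and satisfy $S_a\subsetneq S_b$. The conductance is $k_a/(k_b-k_a)$.

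**Counting contacts.** In a contact, some cube of $S'$ equals $q+\mathbf e_i$ with $q\in S$ and $i\in\{1,2\}$. The cube following $S$ in direction $\mathbf e_3$ is absent, so the top cube of $S'$ has this form. Symmetrically, the bottom cube of $S$ is $q'-\mathbf e_i$ with $q'\in S'$.

Hence a contact of $a$ with a move in row $r_a+1$ arises from a cube $q\in S_a$ in one of two ways. Put $q^*=q+\mathbf e_1-\mathbf e_2$.

- **Type $+$:** the other move follows $a$, and its rod has top $q+\mathbf e_1$. This requires $q^*$ to be present.
- **Type $-$:** the other move precedes $a$, and its rod has bottom $q-\mathbf e_2$. This requires $q^*$ to be absent.

The other rod is determined by $q$. In type $+$ it extends down until it meets a present cube, and in type $-$ it extends up until it meets an absent cube. By monotonicity along $\mathbf e_3$, the condition on $q^*$ is also sufficient, unless this rod runs into $\partial D$. In that case row $r_a+1$ has no covered edge from a neighbour of $\Pi q$ all the way to $\partial D$.

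The same holds for row $r_a-1$. So if $n_a^\pm$ counts the contacts of $a$ in row $r_a\pm1$, then
$$\kappa_a^\pm:=k_a-n_a^\pm\ge0 .$$
Moreover, $\kappa_a^\pm=0$ unless such an uncovered segment exists. Put $\kappa_a=\kappa_a^++\kappa_a^-$ and
$$\mathcal Hu(a)=\sum_bC_{ab}\big(u(a)-u(b)\big)+\kappa_au(a).$$

**Theorem 2.** *The operator $\mathcal H$ is invertible, and its inverse has nonnegative entries. For any function $Y$ of $h$, put $u_Y=\mathcal H^{-1}dY$. Then $u_Y=dU/k$ for some function $U$ of $h$, and for every $F$,*
$$\operatorname{Cov}(F,Y)=\sum\nolimits'_a dF(a)\,u_Y(a),\tag{3}$$
$$\operatorname{Var}Y=\sum\nolimits'_{\{a,b\}}C_{ab}\big(u_Y(a)-u_Y(b)\big)^2+\sum\nolimits'_a\kappa_au_Y(a)^2.\tag{4}$$

*Proof.* We first show that, for every $U$ and $u=dU/k$,
$$d(\mathcal LU)=-\mathcal Hu.\tag{5}$$
Fix $a=(h,h')$ of length $k$. Expand $\mathcal LU(h')-\mathcal LU(h)$ according to the rod $S'$ being moved.

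Suppose first that $S'$ is on another track. If it can be added to both configurations, or removed from both, it contributes $(k/|S'|)(u(b)-u(a))$, where $b$ is the corresponding parallel move. Otherwise it can be added only to $h'$, or removed only from $h$. It then contributes $u(b)$, where $b$ is in contact with $a$.

On the track of $a$, the number of present cubes ranges over an interval determined by the other tracks. Let $u_{ij}$ be the value of $u$ on the move from $i$ to $j$ cubes, and let $a$ correspond to $i<j$. For $l>j$, the relation $(l-i)u_{il}=ku_{ij}+(l-j)u_{jl}$ shows that position $l$ contributes
$$u_{jl}-u_{il}=\frac{k}{l-j}(u_{il}-u_{ij}).$$
The case $l<i$ is symmetric. For $i<l<j$, the contribution is
$$-u_{il}-u_{lj}=-2u_{ij}+\frac{l-i}{j-l}(u_{il}-u_{ij})+\frac{j-l}{l-i}(u_{lj}-u_{ij}).$$
The positions $l=i,j$ together contribute $-2u_{ij}$. Thus this track gives the nested terms and $-2k\,u(a)$. Adding all contributions proves (5).

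For a function $\psi$ of the row, with second difference $\Delta\psi$, only contacts and killing contribute:
$$\mathcal H\psi(a)=-k_a\Delta\psi(r_a)+\kappa_a^+\psi(r_a+1)+\kappa_a^-\psi(r_a-1).\tag{6}$$
If $D$ lies between rows $r_0$ and $r_1$, take $\psi=(r-r_0)(r_1-r)/2$. Then $\psi>0$ on moves and $\mathcal H\psi\ge k>0$. The maximum principle shows that $\mathcal H$ has a nonnegative inverse and that $\mathcal H^{-1}k\le\psi$.

Now solve $-\mathcal LU=Y-\mathbb EY$. By (5), $dU/k=u_Y$. Summation by parts in $-\mathbb E[F\mathcal LU]$ gives (3), and taking $F=Y$ gives (4). ∎

Return to $D_N$. Say that $a$ passes through $x$ if $x\in\Pi S_a$, and put
$$v_3(x)=\sum\nolimits'_{a\text{ through }x}1.$$
Define $v_1$ and $v_2$ by cyclic relabelling. For every bounded $\varphi$ we have $|dY_\varphi|\le\|\varphi\|_\infty k/N^2$. The bound on $\mathcal H^{-1}k$ and (3), used in all three directions, give
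$$|u_{Y_\varphi}|\le C\|\varphi\|_\infty,\qquad|\operatorname{Cov}(h(x),Y_\varphi)|\le C\|\varphi\|_\infty\min_iv_i(x).\tag{7}$$
Also, $u_{Y_\varphi}\ge0$ when $\varphi\ge0$.

## 4. The density of moves

Draw $e_3$ pointing right. Two of the six triangles at an interior vertex $x$ have no horizontal side at $x$. They are opposite and have opposite colours. Call them the *bow-tie* of direction $3$.

For a move $(h,h')$ through $x$, the two tilings differ only on the hexagon of triangles touching $\Pi S$. This hexagon has a covered horizontal edge at its left end in $h$, and at its right end in $h'$. Use the lozenges of $h$ to the left of the bow-tie and those of $h'$ to its right. The result is a tiling of the domain minus the bow-tie.

This map is injective, since the nearest covered edges on the row of $x$ recover the rod. In a triangle with dents, its image consists of all such tilings that have a covered edge on this row on each side of $x$. Indeed, the lozenges between the two nearest such edges are forced.

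**Lemma 3.** *At every interior vertex, $v_1(x)v_2(x)\le C\,\mathbb P\big((x,x+e_3)\text{ is covered}\big)$. The constant depends only on the number of holes.*

*Proof.* We use Kuo's condensation argument [Ku]. Superimpose two tilings as above, with bow-ties of directions $1$ and $2$, viewed as matchings. The four removed triangles are joined in pairs by two disjoint alternating paths. By planarity, opposite triangles are not joined. Hence one path joins the two black triangles.

Exchange the matchings along that path. Each matching now misses one lozenge, covering one of the two horizontal edges at $x$. Fill these in. We have injectively obtained two full tilings, one of which covers $(x,x+e_3)$. If there are no holes, this proves the lemma.

Otherwise, let $J$ be the set of holes enclosed by the path, closed up through $x$. On $J$, one resulting height function $h^+$ is too high by one and the other, $h^-$, is too low by one.

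Apply a cluster swap [Sh]. On the components of $\{h^+-h^-\ge2\}$ meeting $J$, replace $(h^+,h^-)$ by $(h^-+1,h^+-1)$. The difference equals $1$ just outside these components, so the results are height functions. They have the prescribed boundary values. The swapped set is recovered as the components meeting $J$ of the set where the new difference is at most $0$.

The sum of the two functions is preserved, so one of them still covers $(x,x+e_3)$. Summing over the boundedly many choices of $J$ and of sign finishes the proof. ∎

Combining this lemma with (7) gives, at interior vertices,
$$|\operatorname{Cov}(h(x),Y_\varphi)|\le C\|\varphi\|_\infty\min_i\mathbb P\big((x,x+e_i)\text{ is covered}\big)^{1/2}.\tag{8}$$
In particular, $\operatorname{Var}Y_\varphi\le C\|\varphi\|_\infty^2$.

**Lemma 4.** *In the setting of (D), $K^{-1}(b,w)-K_{p(x)}^{-1}(b,w)\to0$ for $b,w$ at bounded distance from $x_N$.*

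*Proof.* We use induction on the distance in the honeycomb graph. Adjacent entries are probabilities, so they converge.

In general, take a geodesic $b=b_0,w_0,b_1,\dots,b_k,w_k=w$. The determinant $\det[K^{-1}(b_i,w_j)]$ is a probability, so it converges. By induction, so do all its entries other than $K^{-1}(b,w)$. Up to sign, the cofactor of that entry is the probability of the lozenges $(b_{j+1},w_j)$.

A geodesic never uses one edge direction in both senses. So these lozenges either all have the same type, or form a chain of two types. In both cases they extend to a tiling of the plane. The limiting cofactor is therefore nonzero by (C), and the remaining entry converges too. ∎

**Lemma 5.** *Uniformly for $x/N$ in compact subsets of $\Lambda$, we have $v_3(x)=v(x/N)+o(1)$. For fixed $k$, moves of length greater than $k$ contribute at most $Ce^{-ck}+o(1)$. The constants depend only on a lower bound for $\min_ip_i$.*

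In infinite volume, $v$ is the growth speed computed in [CF].

*Proof.* Condition on good boundary values of a test triangle around $x/N$. Moves whose rods leave its interior are negligible by (A).

The two triangles $b,w$ of a bow-tie lie on one face of the honeycomb graph. All tilings of their complement therefore enter the cofactor of $K$ with the same sign. So their number, divided by the partition function, is $|K^{-1}(b,w)|$. By Lemma 4, this has a limit $\bar v_i$ for direction $i$.

By (C), $\bar v_1\bar v_2$ is the absolute covariance of two consecutive horizontal edges, namely $\sin^2(\pi p_3)/\pi^2$. The two cyclic variants also hold. Hence
$$\bar v_3=\frac{\sin\pi p_1\,\sin\pi p_2}{\pi\sin\pi p_3}=v .$$

Now consider the bow-tie tilings in which none of the first $k$ edges to the right of $x$ is covered. By inclusion–exclusion, their normalized number is the absolute value of a determinant of order $k+1$. In the limit, after conjugation, the matrix is $I-\mathsf S$ bordered by one row and one column of bounded entries. Here $\mathsf S$ is the sine kernel on $k$ sites.

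Since $0\le\mathsf S\le I$ and $\operatorname{tr}\mathsf S=p_3k$, both $\det(I-\mathsf S)$ and the norm of its adjugate are at most $e^{1-p_3k}$. The bordered determinant is thus $O(ke^{-p_3k})$. The same estimate holds on the left. The description of the image of the bow-tie map now gives both claims. ∎

## 5. Responses to boundary changes are harmonic

A *form* assigns a number to each edge, oriented along $e_i$. It is *closed* on a triangle if its three values there sum to zero. On such a triangle, write $\omega_r$ and $\omega_s$ for its values on the sides $e_1$ and $e_3$, and put
$$\omega\wedge\omega'=\omega_r\omega'_s-\omega_s\omega'_r .$$

For $f$ on white triangles and $g$ on black triangles, let $[fg]$ be the form equal to $f(w)g(b)$ on the edge between $w$ and $b$. It is closed on $w$ if $\sum_{b\sim w}g(b)=0$. It is closed on $b$ if $\sum_{w\sim b}f(w)=0$ or $g(b)=0$.

**Lemma 6.** *Let $\chi\ge0$ be a finitely supported function on vertices. Let $\omega=dH$ and $\omega'$ be closed on all triangles touching its support. Suppose that $\omega\wedge\omega'=0$ on those of one colour, and $\omega\wedge\omega'\ge c(|\omega|^2+|\omega'|^2)$ on those of the other. Then, summing over triangles $t$,*
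$$\sum_t(\max_t\chi)^2|\omega|_t^2\le C\sum_t(\operatorname{osc}_t\chi)^2\max_tH^2 .$$

*Proof.* Write $\chi_t=\max_t\chi$. Stokes' formula gives $\sum_td(\chi^2H)\wedge\omega'=0$. Hence
$$\sum_t\chi_t^2\,\omega\wedge\omega'\le C\sum_t\chi_t|\omega'|_t\,(\operatorname{osc}_t\chi)\max_t|H| .$$
A closed form on $t$ is determined by the two sides at a vertex where $\chi$ is maximal. These sides belong to triangles $t'$ of the other colour with $\chi_{t'}\ge\chi_t$. So the left side is at least $c\sum_t\chi_t^2(|\omega|_t^2+|\omega'|_t^2)$, summed over both colours. Now apply Cauchy–Schwarz. ∎

Let $\tau$ be the lattice translation taking the white neighbour of a black triangle across its side $e_3$ to its neighbour across $e_1$. Thus $E(\tau w)=zE(w)$.

**Lemma 7.** *Take good boundary values on $T_N$. Let $b_0$ be a black triangle that has a side on $\partial T_N$ and is not a dent, and put $f=K^{-1}(b_0,\cdot)$. Then, with $z=z(w/N)$,*
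$$f(\tau^2w)=2\operatorname{Re}z\,f(\tau w)-|z|^2f(w)+o\big(|f(w)|+|f(\tau w)|\big).$$
*This is uniform in the boundary values, in $b_0$, and for $w/N$ in compact subsets of $T^\circ$.*

*Proof.* Take a sequence with $w/N$ convergent, and let $z$ be the complex slope at the limit. Put the origin at $w$, normalize $E(w)=1$, and write $w_j=\tau^jw$ for $j=0,1,2$. We may assume that $f$ does not vanish at all three.

Let $Q$ be a lattice hexagon of fixed size containing the $w_j$ in its interior. Let $M>0$ be the maximum of $|f|$ over the white triangles meeting $Q$.

*Construction of a primitive.* For a unit vector $\alpha\in\mathbb R^3$, put $g=\sum_j\alpha_jK^{-1}(\cdot,w_j)$, extended by zero to the dents. Impose the linear condition
$$g(b_0)=\sum_j\alpha_jf(w_j)=0.\tag{9}$$
Then $[fg]$, set to zero on the edges of $\partial T_N$, is closed on every triangle outside $Q$. It has a primitive $H$ there that vanishes on $\partial T_N$. Impose a second linear condition, that $H$ vanish at one chosen vertex of $\partial Q$. Some unit vector $\alpha$ satisfies both conditions. Lemma 4 then gives $|H|\le CM$ on $\partial Q$.

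*Maximum principle.* We claim that $|H|\le CM$ everywhere outside $Q$. At any interior vertex $x$ outside $Q$,
$$\prod_{i=1}^3\big(H(x+e_i)-H(x)\big)=\prod_{i=1}^3\big(H(x)-H(x-e_i)\big),$$
because both sides equal the product of the values of $f$ and $g$ on the six triangles at $x$. If $f$ and $g$ never vanish, this excludes a local extremum.

In general, let $f_0$ and $g_0$ be the periodic functions whose values around each triangle of the opposite colour are $1,1,-2$. Add a small multiple of $f_0$ to $f$. Adjust $\alpha$ slightly to keep $\sum_j\alpha_jf(w_j)=0$. Then add a small multiple of $g_0$ to $g$.

Generically the new functions never vanish. The new form is closed on the triangles outside $Q$ with no side on $\partial T_N$, and its period around $Q$ is $\pm\sum_j\alpha_jf(w_j)=0$. Apply the maximum principle to its primitive and let the perturbation tend to zero. This proves the claim.

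*Identification of $\alpha$.* Pass to a subsequence along which $\alpha$ converges, and suppose that the limit satisfies $\sum_j\alpha_jz^j\ne0$. Fix a large $R_0$ and then any $R>2R_0$. By (2) and Lemma 4, for large $N$ and $R_0/2\le|b|\le3R$,
$$g(b)=\operatorname{Re}\frac{\lambda}{E(b)\zeta(b)}+O\Big(\frac1{|E(b)|\,|b|^2}\Big),\qquad\lambda\ne0 .$$
Since $z\notin\mathbb R$, some real combination $g'$ of $K^{-1}(\cdot,w_0)$ and $K^{-1}(\cdot,w_1)$ has the same expansion with $i\lambda$ in place of $\lambda$.

On black triangles, $[fg]$ and $[fg']$ are proportional. On a white triangle $w'$, put $\beta=\lambda/(E(w')\zeta(w'))$. Then
$$[fg]\wedge[fg']=f(w')^2|\beta|^2\big(\operatorname{Im}z+O(1/R_0)\big).$$
Apply Lemma 6 with a cutoff equal to one between radii $2R_0$ and $R$, and supported between radii $R_0$ and $2R$. This gives
$$\sum_{2R_0\le|w'|\le R}\frac{|f(w')/E(w')|^2}{|w'|^2}\le CM^2,\tag{10}$$
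with $C$ independent of $R$.

On the other hand, let $w_*$ attain $M$. The form $[fK^{-1}(\cdot,w_*)]$ has period $\pm M$ around every lattice circle of radius $\rho\in[2R_0,R]$. By (2) and Cauchy–Schwarz, the triangles along that circle contribute at least $cM^2/\rho$ to (10). Hence $\log(R/2R_0)\le C$, which is false for large $R$.

Therefore every limit of $\alpha$ is proportional to $(|z|^2,-2\operatorname{Re}z,1)$. Now (9) gives the lemma. ∎

**Lemma 8.** *Consider two good boundary conditions on $T_N$, the second obtained by raising one vertex. Let $\sigma\ge0$ be the difference of their expected height functions. For $\xi\in C_c^\infty(T^\circ)$, uniformly over such pairs,*
$$\sum_x(A\xi)(x/N)\,\sigma(x)=o\Big(\sum_{x\in T_N}\sigma(x)\Big).$$

*Proof.* Raising a corner does not change the dents, so $\sigma$ then vanishes in the interior. Raising any other vertex moves one dent, say from $b_1$ to $b_0$.

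Let $K^{-1}$ and $\tilde K^{-1}$ be the two inverse matrices, extended by zero to their dents. The adjacency matrix with both $b_0$ and $b_1$ retained has a one-dimensional kernel. It is spanned by a function $g$ with $g(b_0)=1$. Every column of $K^{-1}-\tilde K^{-1}$ lies in this kernel. Evaluating at $b_0$ gives
$$K^{-1}(b,w)-\tilde K^{-1}(b,w)=g(b)f(w),\qquad f=K^{-1}(b_0,\cdot).$$
Thus $\omega:=d\sigma=[fg]$ on interior edges.

The form $\omega'=[(f\circ\tau)g]$ is also closed away from the boundary. On white triangles, $\omega\wedge\omega'=0$. On black triangles, Lemma 7 gives
$$\omega'_s=\omega_r,\qquad\omega'_r=2\operatorname{Re}z\,\omega_r-|z|^2\omega_s+o(|\omega|).\tag{11}$$
So $\omega\wedge\omega'=|\omega_r-z\omega_s|^2+o(|\omega|^2)$ there, and Lemma 6 applies.

Rescale the lattice by $1/N$ and normalize $\|\sigma\|_1=1$. For a smooth cutoff $\chi$ supported in $T^\circ$, apply Lemma 6 with $\chi^3$, followed by the Hölder and Sobolev inequalities:
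$$\|\nabla(\chi^3\sigma)\|_2\le C\|\chi^2\sigma\|_2+C\le C\|\chi^3\sigma\|_4^{2/3}+C\le C\|\nabla(\chi^3\sigma)\|_2^{2/3}+C .$$
The additive constant absorbs the discretization error, since $\|\sigma\|_2\le N$.

Hence $\sigma$ is bounded in $H^1_{\rm loc}(T^\circ)$. By (11) and the closedness of $\omega'$, every weak limit $\sigma_\infty$ satisfies
$$\partial_r^2\sigma_\infty=\partial_s\big(2\operatorname{Re}z\,\partial_r\sigma_\infty-|z|^2\partial_s\sigma_\infty\big).$$
By (1), $A\sigma_\infty=0$, and so $\int\sigma_\infty A\xi=0$. ∎

Put $Y_T=N^{-2}\sum_{x\in T_N}h(x)$.

**Proposition 9.** *Let $F$ be increasing in $h$, with $|F|\le N^{10}$ and $\operatorname{Cov}(F,Y_T)=O(1)$. Suppose that, on $\mathcal G_T$, it does not depend on the heights interior to $T_N$. Then $\operatorname{Cov}(F,Y_{A\xi})\to0$ for every $\xi\in C_c^\infty(T^\circ)$.*

*Proof.* Fix $\eta>0$. By (A), comparable good boundary conditions are joined by single raises through good boundary conditions. By Lemma 8, for large $N$ the two conditional expectations of $\eta Y_T\pm Y_{A\xi}$ are increasing functions of good boundary values. The FKG inequality on the sublattice $\mathcal G_T$ gives
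$$|\operatorname{Cov}(F,Y_{A\xi})|\le\eta\operatorname{Cov}(F,Y_T)+o(1).$$
Let $\eta\to0$. ∎

## 6. The equation for the covariance

**Proposition 10.** *For smooth $\varphi$ and $\xi\in C_c^\infty(\Lambda)$, we have $\operatorname{Cov}(Y_\varphi,Y_{A\xi})\to\langle\varphi,\xi\rangle$.*

*Proof.* First let $\varphi$ be a polynomial in $r$ alone. By a partition of unity, we may assume that $\xi$ is supported inside a test triangle $T$. Choose a polynomial $\psi$ with $\psi''=\varphi$ that is positive on the rows of the rescaled domains. Put $\psi_N(r)=\psi(r/N)$ and
$$B=-\mathcal L\Big(\sum_x\psi_N(r(x))h(x)\Big)+\sum_x\Delta\psi_N(r(x))h(x).$$
By (5) and (6),
$$dB(a)=\kappa_a^+\psi_N(r_a+1)+\kappa_a^-\psi_N(r_a-1)\ge0,$$
so $B$ is increasing.

On $\mathcal G_T$, every flip interior to $T_N$ has $\kappa_a=0$. Otherwise an uncovered segment would run to $\partial D_N$, and would cross a macroscopic part of $\Lambda\setminus T$. So on $\mathcal G_T$, the function $B$ does not depend on the interior heights.

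Summation by parts, (8) and Lemma 5 give, for $\varphi'=A\xi$ or $\varphi'=\mathbf 1_{T_N/N}$,
$$\operatorname{Cov}(B,Y_{\varphi'})-\operatorname{Cov}(Y_\varphi,Y_{\varphi'})=\int\psi\,v\,\varphi'+o(1).$$
The second choice shows that $\operatorname{Cov}(B,Y_T)=O(1)$, so Proposition 9 applies to $B$. The first choice and (1) then give
$$\operatorname{Cov}(Y_\varphi,Y_{A\xi})\to-\int\psi\,vA\xi=\int\psi''\xi .$$

The same argument works in the other two lattice directions. Every polynomial of degree at most two is a sum of three polynomials, each constant along one lattice direction. So the proposition holds for all such polynomials.

For general $\varphi$, fix a small $\delta$. Use a partition of unity to write
$$\xi=\sum_j\xi_j,\qquad\operatorname{supp}\xi_j\subset T_j^\circ,\qquad|\xi_j|+\delta^2|A\xi_j|\le C,\tag{12}$$
with $O(\delta^{-2})$ test triangles $T_j$ of diameter $\delta$. Let $P_j$ be a quadratic Taylor polynomial of $\varphi$ on $T_j$.

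Split $Y_{\varphi-P_j}$ into the sum over the interior vertices of $T_{j,N}$ and the rest. By (8), the first part has covariance $O(\delta^3)$ with $Y_{A\xi_j}$. The covariance of the second part tends to zero, by Proposition 9 applied to its positive and negative coefficients separately. Hence
$$\operatorname{Cov}(Y_\varphi,Y_{A\xi_j})=\langle\varphi,\xi_j\rangle+O(\delta^3)+o(1).$$
Sum over $j$, let $N\to\infty$, and then let $\delta\to0$. ∎

## 7. The Dirichlet boundary condition

Fix a nonnegative $\varphi\in C_c^\infty(\Lambda)$, and put $\Gamma_N(x)=\operatorname{Cov}(h(x),Y_\varphi)\in[0,C]$. Let $\Gamma$ be a subsequential weak-$*$ limit on $\Lambda$ of the rescaled step functions $\Gamma_N$.

By Proposition 10, $A\Gamma=\varphi$, so $\Gamma$ is smooth. By (8), $\Gamma\le C\min_i\sqrt{p_i}$. By (B), its extension by zero is continuous on $\Omega$. It remains to control $\Gamma$ at $\partial\Omega$.

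**Proposition 11.** *We have $\Gamma(x)\to0$ as $x\to\partial\Omega$. Consequently, $\Gamma=G\varphi$.*

*Proof.* The second claim follows from the first by the maximum principle. Suppose that $m=\limsup_{x\to\partial\Omega}\Gamma(x)>0$, and put $V=\{\Gamma\ge m/2\}$. On $\{\Gamma\ge m/4\}$ we have $\min_ip_i\ge\gamma$ for some $\gamma>0$.

The idea is that contacts form a flow which is conserved except where the walk is killed. For a suitable lattice direction, this flow crosses the boundary layer in one sense only. The energy bound (4) then forces $u_{Y_\varphi}$ to be small in the layer.

**Step 1: a flat piece of boundary.** Let $\Sigma\subset\mathbb R^3$ be the surface $\{\bar q=\mathfrak h(\Pi q)\}$ over $\overline\Omega$. We claim that there are $y_n\in\partial\Sigma$ and $\rho_n\to0$ with two properties:

- $(\Sigma-y_n)/\rho_n$ converges locally to a Lipschitz surface $\Sigma_\infty$ over a half-plane, bounded by a line $\mathbb R\nu$;
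- the rescaled area of $\Omega\setminus V$ tends to zero on bounded sets.

Indeed, replace $A$ by the Laplacian outside $\{\Gamma>m/4\}$. The resulting operator is uniformly elliptic, and $\max(\Gamma,m/2)$ is a weak subsolution near $\partial\Omega$. Take $x_n\to\partial\Omega$ with $\Gamma(x_n)\to m$, and put $d_n=\operatorname{dist}(x_n,\partial\Omega)$. Let $m_n\to m$ be the supremum of $\Gamma$ within distance $\sqrt{d_n}$ of $\partial\Omega$.

In that region, $m_n-\max(\Gamma,m/2)$ is a nonnegative supersolution, and its value at $x_n$ tends to zero. Apply the weak Harnack inequality [GT, Theorem 8.18] along chains of balls. It shows that $\Omega\setminus V$ has area $o(d_n^2)$ in the ball of radius $2d_n$ about $x_n$.

Rescale by $d_n$ and extract a limiting surface. Its boundary is a Lipschitz curve. Blow up at a point of differentiability inside the ball, and take a diagonal sequence. This proves the claim. It also shows that $\min_ip_i\ge\gamma$ almost everywhere on $\Sigma_\infty$.

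**Step 2: the direction.** After a cyclic relabelling and a rescaling of $\nu$, we may assume that $\nu_1,\nu_2\ge0$ and $\nu_1+\nu_2=1$. Put
$$\ell(q)=\nu_2q_1-\nu_1q_2,\qquad\ell'(q)=q_1+q_2 .$$
On $\Sigma_\infty$, the function $\ell$ has constant sign, and
$$|\ell(q)|\asymp\operatorname{dist}(q,\mathbb R\nu),\qquad|q|\le C\big(|\ell(q)|+|\ell'(q)|\big).\tag{13}$$
If $\nu_1=\nu_2$, then $\ell=r/2$ and the boundary is a row. Otherwise rows cross the boundary, and along them $\partial_s\ell=(\nu_1-\nu_2)p_3$. This gives the sign and the first estimate. The second follows because $\ell'(\nu)=1$.

Both $\ell$ and $\ell'$ are constant on rods. Orient every contact $a\to b$ towards the higher row. Then $\ell$ increases by $\nu_2$ in type $+$ and by $\nu_1$ in type $-$. Call a contact *steep* if the increase is $\max(\nu_1,\nu_2)\ge1/2$.

**Step 3: an upper bound.** Fix a small $\delta$, then take $n$ large, and then $N$ large. Constants below do not depend on $\delta$, $n$ or $N$. Put $R=N\rho_n$, move the origin to $Ny_n$, and write $u=u_{Y_\varphi}\in[0,C]$.

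Let $\eta(t)=\min(1,(2-|t|)_+)$, and let $M$ be a large constant. Define
$$\chi(a)=\eta\big(\ell(a)/(\delta R)\big)\,\eta\big(\ell'(a)/R\big)$$
if $S_a$ meets the ball of radius $MR$, and $\chi(a)=0$ otherwise.

We may ignore all terms involving configurations outside $\mathcal G$. The remaining rods lie within $o(N)$ of $N\Sigma$. By (13), every rod with $\chi\ne0$, and every rod in contact with one, lies well inside the ball. These rods project into a strip of at most $C\delta R^2$ vertices. Since $u$ and $\Gamma_N$ are bounded and nonnegative, (3) gives, for the moves in this strip,
$$\sum\nolimits' k_au(a)^2\le C\sum_{x\in\text{strip}}\Gamma_N(x)\le C\delta R^2.\tag{14}$$

Since $|n_a^+-n_a^-|\le\kappa_a$, formula (4) gives
$$\Big|\sum\nolimits'_{a\to b}\big(\chi(b)u(b)^2-\chi(a)u(a)^2\big)\Big|\le\sum\nolimits'_a\kappa_au(a)^2\le C .$$
Each move has at most $2k_a$ contacts. So (4), (14) and Cauchy–Schwarz give
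$$\sum\nolimits'_{a\to b}\chi(b)\,|u(b)^2-u(a)^2|\le C\sqrt\delta R .$$
It follows that
$$\Big|\sum\nolimits'_{a\to b}\big(\chi(b)-\chi(a)\big)u(a)^2\Big|\le C\sqrt\delta R .$$
Changes of the second factor of $\chi$ contribute $O(\delta R)$ by (14). Changes of the first factor all have the same sign by Step 2.

Call a move in the ball *central* if $1.1\,\delta R\le|\ell|\le1.9\,\delta R$ and $|\ell'|\le R$. A steep contact leaving a central move changes the first factor by at least $1/(2\delta R)$. Therefore
$$\sum\nolimits'_{\substack{a\text{ central, with a}\\\text{steep outgoing contact}}}u(a)^2\le C\delta^{3/2}R^2.\tag{15}$$

**Step 4: a lower bound.** Consider the part of $N\Sigma$ in the ball where $1.2\,\delta R\le|\ell|\le1.8\,\delta R$ and $|\ell'|\le R/2$. By Step 1 and (13), its projection meets $NV$ in area at least $c\delta R^2$. For fixed $n$, this intersection is $N$ times a compact subset of $\Lambda$. Let $W$ be the set of vertices within distance $2$ of it. Weak convergence of $\Gamma_N$ gives
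$$\sum_{x\in W}\ \sum\nolimits'_{a\text{ through }x}u(a)\ge c\delta R^2 .$$

By Lemma 5, we may discard moves longer than a constant $k$ and keep half of this bound. Since $u(a)=dU(a)/k_a$, its value on a move is the average of its values on the flips composing that move. Hence the flips within distance $k$ of $W$ satisfy
$$\sum\nolimits'u(a)\ge c\delta R^2.\tag{16}$$

For such a flip, adding a cube $q$, consider the six lattice segments of length $k'$ starting at $\Pi q^*$. By (C) and (D), each has no covered edge with probability at most $e^{-\gamma k'}+o(1)$. Choose the constant $k'$ so large that (16) persists for the flips where all six segments contain a covered edge.

For these flips, $q^*-(1,1,1)$ is present and $q^*+(1,1,1)$ is absent. Hence every $q^*-k'\mathbf e_i$ is present and every $q^*+k'\mathbf e_i$ is absent. We can therefore make $q^*$ present by adding at most $k'^3$ cubes that are coordinatewise at most $q^*$. Likewise, we can make it absent by removing at most $k'^3$ cubes that are coordinatewise at least $q^*$.

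Since $q$ and $q^*$ are incomparable, all these flips commute with the flip of $q$. The state of $q^*$ selects the type of the outgoing contact, and this contact exists by (A).

Thus each remaining flip is joined, by a bounded number of parallel links of conductance one, to a central flip with a steep outgoing contact. Each link and each endpoint is used a bounded number of times, because all changes are local. Their normalized numbers are $O(\delta R^2)$. So Cauchy–Schwarz, (4), (15) and (16) give
$$c\delta R^2\le C(\delta R^2)^{1/2}\Big((\delta^{3/2}R^2)^{1/2}+1\Big).$$
Letting $N\to\infty$ gives $c\le C\delta^{1/4}$. This is false for small $\delta$, so $m=0$. ∎

## 8. Proof of Theorem 1

**Covariance.** Proposition 11 gives $\operatorname{Var}Y_\varphi\to\langle\varphi,G\varphi\rangle$ for $\varphi\in C_c^\infty(\Lambda)$. It also gives $\|G\varphi\|_\infty\le C\|\varphi\|_\infty$.

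The probability that $(x,x+e_i)$ is covered converges weakly to $p_i$. At almost every point of $\Omega\setminus\Lambda$, some $p_i$ vanishes. So (8) gives, for continuous $\varphi$,
$$\limsup_N\operatorname{Var}Y_\varphi\le C\|\varphi\|_\infty\int_\Lambda|\varphi| .$$
By approximation, the variance formula holds for all continuous $\varphi$. It also applies to test triangles with good boundary values, uniformly in those values.

**Gaussianity.** By Dirichlet's principle, $\langle\varphi-A\xi,G(\varphi-A\xi)\rangle$ can be made arbitrarily small with $\xi\in C_c^\infty(\Lambda)$. So we may assume that $\varphi=A\xi$.

Decompose $\xi$ as in (12). Let $X$ and $X_j$ be the centred versions of $Y_\varphi$ and $Y_{A\xi_j}$. Let $\mathcal F_j$ be generated by the heights not interior to $T_{j,N}$, and put $W_j=X-\mathbb E[X\mid\mathcal F_j]$.

Apply the covariance result to both $\Omega$ and $T_j$. The variance of $X_j$ and its conditional variance have the same limit, $\langle\xi_j,A\xi_j\rangle\le C$. Thus, as $N\to\infty$,
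$$\mathbb E[X_j\mid\mathcal F_j]\xrightarrow{L^2}0,\qquad\mathbb E[X_jW_j\mid\mathcal F_j]\xrightarrow{L^1}\langle\varphi,\xi_j\rangle,\qquad\mathbb EW_j^2\le C\delta^4+o(1).\tag{17}$$

We also need a tail estimate. Let $\Theta(t)=\operatorname{sign}(t)(|t|-M)_+$. By (3),
$$\mathbb E\big[X_j^2;\,|X_j|>2M\big]\le2\,\mathbb E[X_j\Theta(X_j)]=2\sum\nolimits'_ad\big(\Theta(X_j)\big)(a)\,u_{X_j}(a).$$
By (7), $|u_{X_j}|\le C\delta^{-2}$. Each vertex of $T_{j,N}$ through which $a$ passes contributes at most $C(\delta N)^{-2}$ to $|dX_j(a)|$.

For large $N$, a move of length at most $k$ changes $\Theta(X_j)$ only if $|X_j|>M-1$. There are at most $k^2$ such moves with a given lower configuration and through a given vertex. Chebyshev's inequality, and Lemma 5 for the longer moves, give
$$\mathbb E\big[X_j^2;\,|X_j|>2M\big]\le C\delta^{-2}\big(k^2M^{-2}+e^{-ck}\big)+o(1).$$
With $M=\delta^{-3/2}$ and $k=\lceil\delta^{-1/4}\rceil$, this is $O(\delta^{1/2})+o(1)$. Therefore
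$$\mathbb E\big[|X_j|\min(|W_j|,W_j^2)\big]\le CM\delta^4+C\delta^{1/4}\delta^2+o(1)=O(\delta^{9/4})+o(1).$$

Now fix $t$. Write $e^{itX}=e^{it(X-W_j)}e^{itW_j}$ and expand the last factor to first order. Since $X-W_j$ is $\mathcal F_j$-measurable, (17) and the last estimate give
$$\mathbb E[X_je^{itX}]=it\langle\varphi,\xi_j\rangle\,\mathbb Ee^{itX}+O(\delta^{9/4})+o(1).$$
Sum over the $O(\delta^{-2})$ indices, let $N\to\infty$, and then let $\delta\to0$. The second moments of $X$ are bounded, so every subsequential limit has a characteristic function $\Phi$ satisfying
$$\Phi'(t)=-t\,\langle\varphi,\xi\rangle\,\Phi(t).$$
Hence the limit is Gaussian, with variance $\langle\varphi,\xi\rangle=\langle\varphi,G\varphi\rangle$. ∎

## References

- [Ag] A. Aggarwal, *Universality for lozenge tiling local statistics*, Ann. of Math. 198 (2023); arXiv:1907.09991.
- [ADPZ] K. Astala, E. Duse, I. Prause, X. Zhong, *Dimer models and conformal structures*, arXiv:2004.02599.
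- [BG] A. Bufetov, V. Gorin, *Fourier transform on high-dimensional unitary groups with applications to random tilings*, arXiv:1712.09925.
- [BGG] G. Borot, V. Gorin, A. Guionnet, *Macroscopic asymptotics in discrete beta-ensembles and random tilings*, arXiv:2601.16377.
- [BLR] N. Berestycki, B. Laslier, G. Ray, *Dimers and imaginary geometry*, Ann. Probab. 48 (2020).
- [BNR] T. Berggren, M. Nicoletti, M. Russkikh, *Perfect t-embeddings of uniformly weighted Aztec diamonds and tower graphs*, arXiv:2303.10045.
- [CEP] H. Cohn, N. Elkies, J. Propp, *Local statistics for random domino tilings of the Aztec diamond*, Duke Math. J. 85 (1996).
- [CF] S. Chhita, P. Ferrari, *A combinatorial identity for the speed of growth in an anisotropic KPZ model*, Ann. Inst. Henri Poincaré D 4 (2017).
- [CKP] H. Cohn, R. Kenyon, J. Propp, *A variational principle for domino tilings*, J. Amer. Math. Soc. 14 (2001).
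- [CLR] D. Chelkak, B. Laslier, M. Russkikh, *Bipartite dimer model: perfect t-embeddings and Lorentz-minimal surfaces*, arXiv:2109.06272; see also arXiv:2001.11871.
- [DS] D. De Silva, O. Savin, *Minimizers of convex functionals arising in random surfaces*, Duke Math. J. 151 (2010).
- [Go] V. Gorin, *Lectures on Random Lozenge Tilings*, Cambridge University Press, 2021.
- [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer.
- [H1] J. Huang, *Height fluctuations of random lozenge tilings through nonintersecting random walks*, arXiv:2011.01751.
- [H2] J. Huang, *Height fluctuation for lozenge tilings of polygons*, arXiv:2609.04789.
- [HS] B. Helffer, J. Sjöstrand, *On the correlation for Kac-like models in the convex case*, J. Stat. Phys. 74 (1994).
- [Ke1] R. Kenyon, *Local statistics of lattice dimers*, Ann. Inst. H. Poincaré Probab. Statist. 33 (1997).
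- [Ke2] R. Kenyon, *The Laplacian and Dirac operators on critical planar graphs*, Invent. Math. 150 (2002).
- [Ke3] R. Kenyon, *Height fluctuations in the honeycomb dimer model*, Comm. Math. Phys. 281 (2008).
- [KO] R. Kenyon, A. Okounkov, *Limit shapes and the complex Burgers equation*, Acta Math. 199 (2007).
- [KOS] R. Kenyon, A. Okounkov, S. Sheffield, *Dimers and amoebae*, Ann. of Math. 163 (2006).
- [KS] R. Kenyon, S. Sheffield, *Dimers, tilings and trees*, J. Combin. Theory Ser. B 92 (2004).
- [Ku] E. Kuo, *Applications of graphical condensation for enumerating matchings and tilings*, Theoret. Comput. Sci. 319 (2004).
- [La] B. Laslier, *Central limit theorem for lozenge tilings with curved limit shape*, preprint, 2021.
- [LRS] M. Luby, D. Randall, A. Sinclair, *Markov chain algorithms for planar lattice structures*, SIAM J. Comput. 31 (2001).
- [NS] A. Naddaf, T. Spencer, *On homogenization and scaling limit of some gradient perturbations of a massless free field*, Comm. Math. Phys. 183 (1997).
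- [Pe] L. Petrov, *Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field*, Ann. Probab. 43 (2015).
- [Sh] S. Sheffield, *Random surfaces*, Astérisque 304 (2005).
- [Wi] D. Wilson, *Mixing times of lozenge tiling and card shuffling Markov chains*, Ann. Appl. Probab. 14 (2004).
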